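\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\numberwithin{equation}{subsection}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{Definition}[equation]{Definition}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Qp}{\bar{\mathbb Q}_p}
\newcommand{\lps}{[\![}
\newcommand{\rps}{]\!]}
\newcommand{\ab}{{\rm ab}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Isom}{{\rm Isom}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\Out}{{\rm Out}}
\newcommand{\Inn}{{\rm Inn}}
\newcommand{\inn}{{\rm inn}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\rH}{{\rm H}}
\newcommand{\La}{\Lambda}
\newcommand{\calK}{{\mathcal K}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\Tor}{$({\rm Tor}_p)$}
\newcommand{\Tate}{$({\rm Tate}_p)$}

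\begin{document}

\title[The anabelian conjecture over cyclotomic fields]{Grothendieck's anabelian conjecture\\ over infinite cyclotomic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Grothendieck's anabelian conjecture for hyperbolic curves over the maximal abelian extension of $\Q$ and over its finitely generated extensions. We obtain the form for open homomorphisms, for both profinite and geometrically pro-$p$ fundamental groups, and deduce the birational version in all dimensions. We also prove the form for isomorphisms over every Kummer-faithful Galois extension of a finitely generated field of characteristic zero, and over the field of totally real numbers. The main step shows that, over these fields, an equivariant surjection onto a pro-$p$ surface group is determined up to conjugation by its abelianization.
\end{abstract}


\maketitle

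\tableofcontents

\section*{Introduction}

In this paper, we prove that a hyperbolic curve over $\Q^\ab=\Q(\mu_\infty)$, together with all dominant maps to it, can be recovered from its \'etale fundamental group over the absolute Galois group. The method also applies to many other infinite extensions of finitely generated fields.

We begin by recalling the problem. Let $k$ be a field of characteristic zero, $X$ a smooth variety over $k$, and $\Sigma$ a non-empty set of primes. Write $\Delta^\Sigma_X$ for the maximal pro-$\Sigma$ quotient of $\pi_1(X_{\bar k})$. The corresponding quotient of $\pi_1(X)$ is an extension
\[
1\to \Delta^\Sigma_X\to \Pi^\Sigma_X\to G_k\to 1.
\]
For a hyperbolic curve $Y$ over $k$, dominant morphisms induce open homomorphisms, so we have a map
\begin{equation}\tag{H}
\Hom^{\rm dom}_k(X,Y)\to \Hom^{\rm open}_{G_k}(\Pi^\Sigma_X,\Pi^\Sigma_Y)/\Inn(\Delta^\Sigma_Y).
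\end{equation}
When $X$ is also a hyperbolic curve, this restricts to
\begin{equation}\tag{I}
\Isom_k(X,Y)\to \Isom_{G_k}(\Pi^\Sigma_X,\Pi^\Sigma_Y)/\Inn(\Delta^\Sigma_Y).
\end{equation}
Grothendieck \cite{Gr} conjectured that these maps are bijective when $k$ is finitely generated and $\Sigma$ is the set of all primes. After work of Nakamura \cite{Na} and Tamagawa \cite{Ta}, Mochizuki \cite{Mo1} proved that (H) is bijective when $k$ embeds in a finitely generated extension of $\Q_p$ for some $p\in\Sigma$. For (I), he could replace $\Q_p$ by the completion of its maximal unramified extension \cite{Mo2}.

These proofs use Frobenius weights or $p$-adic Hodge theory over the base field, and they need the cyclotomic character to be large. Over $\Q^\ab$ this character is trivial and every prime is infinitely wildly ramified. Nevertheless, there has been evidence that the conjecture should survive. Hoshi, Mochizuki and Tsujimura \cite{HMT} proved an anabelian theorem over finite extensions of $\Q^\ab$ for the higher-dimensional configuration spaces of curves of genus zero. Tsujimura \cite{Ts1} proved the birational version for isomorphisms of function fields of curves over cyclotomic extensions of number fields. In another direction, the Kummer-faithful fields of \cite{Mo3} are expected to be suitable base fields. Over them, Hoshi \cite{Ho} treated those isomorphisms between fundamental groups of affine curves which are assumed to preserve the decomposition groups of points. See also \cite{Ts2} for curves of genus zero over certain infinitely ramified $p$-adic fields. To our knowledge, even the bijectivity of (I) for profinite fundamental groups of curves of positive genus was open over $\Q^\ab$.

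Our first result (Theorem \ref{thm:cyc}) is the following.
\begin{quote}
\emph{If $k$ is a subfield of a finitely generated extension of $\Q^\ab$, then {\rm (H)} is bijective for all $X$, $Y$ and $\Sigma$.}
\end{quote}
We deduce that, over such a field, open homomorphisms between absolute Galois groups of function fields of any dimension come from field embeddings (Theorem \ref{thm:bir}).

Only two properties of the base field enter the proof. Let $K$ be finitely generated over $\Q$, let $L/K$ be a Galois extension, and let $p\in\Sigma$. Condition \Tor\ asks that abelian varieties have finite $p$-power torsion over all finite extensions of $L$. Condition \Tate\ asks that Faltings' isogeny theorem hold over these extensions. The general result (Theorem \ref{thm:main}) is:
\begin{quote}
\emph{Let $k$ be a subfield of $L$. If \Tor\ holds, then {\rm (I)} is bijective. If \Tate\ also holds, then {\rm (H)} is bijective.}
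\end{quote}
Both conditions hold for the field obtained from $K$ by adjoining all roots of all elements of $K$, and for the maximal pro-$q$ extension of $K(\mu_\infty)$ when $q\neq p$. The first holds whenever $L$ is Kummer-faithful. It also holds for the field $\Q^{\rm tr}$ of totally real numbers, hence for $\Q^{\rm tr}(\sqrt{-1})$, which is pseudo-algebraically closed \cite{Po}.

Here is an outline of the argument. We show that a $G_L$-equivariant homomorphism is automatically equivariant for an open subgroup of $G_K$, and then we apply Mochizuki's theorem. Suppose that $Y$ is proper, let $\Delta$ be its geometric pro-$p$ fundamental group, and set $H=\Delta^\ab$. The Iwasawa algebra $\La=\Z_p\lps H\rps$ is the ring of functions on the formal deformation space of the trivial character of $\Delta$. The $\La$-module $[\Delta,\Delta]^\ab$ interpolates the homology of the abelian covers of $Y$. Under \Tor, every $G_L$-invariant function on this space is constant, because its derivative vanishes at the characters of finite order. It follows that equivariant maps into $[\Delta,\Delta]^\ab$ are controlled by their values at one such character. At that character we can use Bogomolov's homotheties, although they need not lie in $G_L$. By climbing a tower of abelian covers, we find that an equivariant surjection onto $\Delta$ is determined by its abelianization (Theorem \ref{thm:rigid}). Under \Tate, the abelianization is fixed by an open subgroup of $G_K$, and we are done. For isomorphisms we can avoid \Tate: a congruence for Lefschetz numbers in abelian covers shows that the centralizer of $G_L$ in $\Out(\Delta)$ is finite (Theorem \ref{thm:finite}).

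Several of the tools have a history. The Galois action on $[\Delta,\Delta]^\ab$ was first studied by Ihara \cite{Ih}. The Galois action on the space of characters and the role of its torsion points appear in work of Esnault and Kerz \cite{EK}, and Lemma \ref{lem:inv} is in the spirit of Chai's rigidity theorem \cite{Ch}. Bogomolov's homotheties were applied to cyclotomic extensions by Zarhin \cite{Za}, and to fundamental groups by Litt \cite{Li}.

We do not know whether \Tate\ is needed for (H), or whether \Tor\ can be weakened. In particular, we do not treat the solvable closure of $\Q$, or the maximal abelian extension of a CM field.

\medskip

\noindent{\bf Notations:} We fix a prime $p$. All fields have characteristic zero, and varieties are geometrically connected. We write $G_k$ for the absolute Galois group of $k$, $\chi:G_k\to\Z_p^\times$ for the cyclotomic character, and $V_pA$ for the rational Tate module of an abelian variety $A$. Without a superscript, $\Delta_X$ is the geometric pro-$p$ fundamental group. Homomorphisms of profinite groups are continuous, commutator subgroups are closed, and $\inn(\gamma)$ is conjugation by $\gamma$. For a $\Z_p$-module $M$ we set $M_\Q=M\otimes_{\Z_p}\Q_p$.

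\section{Preliminaries}

Here we state the theorems that we use over finitely generated fields, introduce the conditions on the base field, and collect some facts on curves and their fundamental groups.

\subsection{Finitely generated fields}
Let $K$ be finitely generated over $\Q$, and let $A$, $B$ be abelian varieties over $K$.

\begin{thm}[Faltings \cite{Fa}]
The $G_K$-module $V_pA$ is semisimple, and $\Hom_K(A,B)\otimes\Q_p=\Hom_{G_K}(V_pA,V_pB)$.
\end{thm}

\begin{thm}[Bogomolov \cite{Bo}; see also {\cite[\S 4]{Za}}]\label{thm:bog}
If $A\neq0$, the image of $G_K$ in $\GL(V_pA)$ contains an open subgroup of the group $\Z_p^\times$ of scalars.
\end{thm}

\begin{thm}[Mochizuki {\cite[Theorem A]{Mo1}}]\label{thm:moch}
For $k=K$ and $\Sigma=\{p\}$, the map {\rm (H)} is bijective for every smooth variety $X$ and every hyperbolic curve $Y$.
\end{thm}

Given finitely many smooth projective varieties over $K$, we call $z\in G_K$ a \emph{homothety} for them if it acts on all the spaces $(\Delta^\ab)_\Q$ by the same scalar $\lambda\in1+2p\Z_p$, with $\lambda\neq1$. Applying Theorem \ref{thm:bog} to the product of their Albanese varieties, we see that every open subgroup of $G_K$ contains homotheties, and that all $\lambda\ne1$ close enough to $1$ occur. If one of the spaces is non-zero, the Weil pairing gives $\chi(z)=\lambda^2$.

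\subsection{Conditions on the base field}
Let $L/K$ be a Galois extension inside $\bar K$.

\begin{Definition}
We say that $L/K$ satisfies \Tor, resp.\ \Tate, if for every finite extension $K'/K$ and all abelian varieties $A$, $B$ over $K'$ we have
\[
(V_pA)^{G_{LK'}}=0,\quad\hbox{resp.}\quad \Hom_{LK'}(A,B)\otimes\Q_p=\Hom_{G_{LK'}}(V_pA,V_pB).
\]
\end{Definition}

Both conditions pass from $L/K$ to $LK'/K'$. By definition, if $L$ is Kummer-faithful then the groups $A(LK')$ have no non-zero divisible element, so \Tor\ holds. For cyclotomic extensions, part (a) below is essentially due to Ribet \cite{Ri} and Zarhin \cite{Za}.

\begin{prop}\label{prop:ex}
a) Suppose that $L\supset K(\mu_\infty)$ and set $C=\Gal(L/K(\mu_\infty))$. Then \Tor\ and \Tate\ hold in each of the following cases:
\begin{itemize}
\item[i)] $C$ has finite exponent (for example, $L=K(\mu_\infty)$);
\item[ii)] $C$ has order prime to $p$;
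\item[iii)] $L$ is generated by all roots of all elements of $K$.
\end{itemize}

b) The extension $\Q^{\rm tr}/\Q$ satisfies \Tor.
\end{prop}

\begin{proof}
a) We can assume $A\neq0$. Let $W$ be either $(V_pA)^{G_{LK'}}$ or $\Hom_{G_{LK'}}(V_pA,V_pB)$. It is a representation of $\Gal(LK'/K')$. A homothety $z$ for $A$ and $B$ acts on it by $\lambda$ in the first case and trivially in the second.

The image of $\Gal(LK'/K'(\mu_\infty))\subset C$ in $\GL(W)$ has an open torsion-free pro-$p$ subgroup. In cases (i) and (ii) this subgroup is trivial. In case (iii), conjugation by $z$ raises its elements to the power $\chi(z)=\lambda^2$. Since $z$ is central in $\GL(W)$, the subgroup is again trivial. So some open subgroup $G'\subset G_{K'}$ acts on $W$ through its image in $\hat\Z^\times$, and we can assume that its image in $\GL(W)$ is torsion-free and pro-$p$. The groups $\Z_q^\times$, $q\neq p$, have finite $p$-Sylow subgroups, so $G'$ acts through $\chi$. Take $z\in G'$. Since $\lambda^2$ generates an open subgroup of $\Z_p^\times$, an open subgroup of $G'$ acts on $W$ through the closure of $\langle z\rangle$.

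In the second case this subgroup acts trivially, and \Tate\ follows from Faltings' theorem. In the first case it acts by a character $\epsilon$ with $\epsilon^2=\chi$. Embed the corresponding finitely generated field in a finite extension of $\Q_p$. There $V_pA$ is Hodge--Tate \cite{Fo}, while $\epsilon$ has weight $1/2$. Hence $W=0$.

b) By Weil restriction, it is enough to show that $W=(V_pB)^{G_{\Q^{\rm tr}}}$ vanishes for $B$ defined over $\Q$. By Faltings' theorem, $W$ is the image of an idempotent $e\in{\rm End}_\Q(B)\otimes\Q_p$. Let $c$ be a complex conjugation. For $\phi\in{\rm End}_\Q(B)$, the map $c\phi$ is antilinear on the complex vector space $\rH_1(B({\mathbb C}),{\mathbb R})$, so it has trace zero. Hence $\tr(ce)=0$. But $c$ acts trivially on $W$, so $\tr(ce)=\dim W$.
\end{proof}

\subsection{Maps to curves}
Let $C$ be a smooth projective curve of genus at least $2$ over an algebraically closed field. Recall that $\Aut(C)$ acts faithfully on $\Delta_C^\ab$ and that $\Delta_C$ has trivial center.

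\begin{lemma}\label{lem:unique}
A rational map from a smooth variety $P$ to $C$ is a morphism. If $P$ is projective, a dominant morphism $P\to C$ is determined by the induced map $\Delta_P^\ab\to\Delta_C^\ab$.
\end{lemma}

\begin{proof}
Embed $C$ in its Jacobian. The first claim is Weil's extension theorem. Two dominant morphisms that induce the same map differ by a translation which preserves $C$. This is an automorphism of $C$ acting trivially on $\Delta_C^\ab$, so it is the identity.
\end{proof}

\subsection{Commutator modules}\label{ss:modules}
Let $\Delta$ be a finitely generated pro-$p$ group. Set
\[
H=\Delta^\ab,\qquad \La=\Z_p\lps H\rps,\qquad M=[\Delta,\Delta]^\ab .
\]
We write $[h]\in\La$ for the element given by $h\in H$, and $I\subset\La$ for the augmentation ideal. Conjugation makes $M$ a finitely generated $\La$-module, and the commutator gives a surjection $\wedge^2H\to M/IM$.

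By a \emph{character} we always mean a character $\psi:H\to\Qp^\times$ of finite order. We extend it to $\La$. An element of $\La$ that vanishes at all characters is zero. For $\psi\neq1$, let $\Delta_\psi\subset\Delta$ be its kernel and set
\[
M(\psi)=M\otimes_{\La,\psi}\Qp,\qquad \rH_1(\Delta,\psi)=\Delta_\psi^\ab\otimes_{\La,\psi}\Qp .
\]
The natural map
\begin{equation}\label{fibre}
M(\psi)\to \rH_1(\Delta,\psi)
\end{equation}
is injective. Indeed, the kernel of $M_{\Delta_\psi}\to\Delta_\psi^\ab$ is a quotient of $\rH_2(\Delta_\psi/[\Delta,\Delta],\Z_p)$, on which $\Delta$ acts trivially.

Now let $\Delta=\Delta_Y$, for a smooth projective curve $Y$ of genus $g\geq2$. The standard presentation gives a free resolution $P_\bullet$ of $\Z_p$ over $\Z_p\lps\Delta\rps$, with ranks $1,2g,1$. By Shapiro's lemma, $M=\rH_1(\La\otimes P_\bullet)$. The map $\La\to\La^{2g}$ in this complex has coordinates $\pm([h_i]-1)$, for a basis $(h_i)$ of $H$. These are coprime in the factorial ring $\La$, so the cokernel is torsion-free. Hence \emph{$M$ is torsion-free of rank $2g-2$}. In particular, $M$ embeds in a free module, and $(M/IM)_\Q\neq0$. For $\psi\neq1$, the only homology of $\Qp\otimes_\psi P_\bullet$ is $\rH_1(\Delta,\psi)$, which has dimension $2g-2$.

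Suppose that $\sigma\in\Aut(\Delta)$ induces the identity on a quotient $Q$ of $H$. Lift the identity of $\Z_p$ to a $\sigma$-semilinear endomorphism of $P_\bullet$. This acts linearly on $\Z_p\lps Q\rps\otimes P_\bullet$, and its alternating trace is the Reidemeister trace
\[
R_Q(\sigma)\in\Z_p\lps Q\rps .
\]
If $\psi\neq1$ is a character of $Q$, then
\begin{equation}\label{lefschetz}
\psi(R_Q(\sigma))=-\tr(\sigma\,|\,\rH_1(\Delta,\psi)).
\end{equation}
If $\sigma$ acts on $H$ as a scalar $\mu$, it acts on $\rH_2(\Delta,\Z_p)\subset\wedge^2H$ as $\mu^2$. In that case the value of $R_Q(\sigma)$ at the trivial character is $1-2g\mu+\mu^2$.

\begin{lemma}\label{lem:order}
There is an integer $c=c(g,p)\geq1$ with the following property. Let $\psi\neq1$ have order dividing $p^n$, let $\sigma\in\Aut(\Delta)$ fix $\psi$, and let $\nu\in\Q_p^\times$. If an eigenvalue $\epsilon$ of $\nu\sigma$ on $\rH_1(\Delta,\psi)$ is a root of unity, then $\epsilon^{cp^n}=1$.
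\end{lemma}

\begin{proof}
The space and the operator are defined over $\Q_p(\mu_{p^n})$, so $\epsilon$ has degree at most $2g-2$ over this field. Hence the $p$-part of its order is at most $(2g-2)p^n$, and the prime-to-$p$ part divides $p^f-1$ for some $f\leq 2g-2$.
\end{proof}

\section{Invariant functions on the space of characters}

In this section, $H$ is any free $\Z_p$-module of finite rank, $\La=\Z_p\lps H\rps$, and $\calK$ is the fraction field of $\La$. We describe the elements of $\calK$ that are invariant, up to factors from $[H]$, under a group of automorphisms of $H$.

\subsection{Logarithmic derivatives}
There is a continuous $\GL(H)$-equivariant derivation
\[
d:\La\to\La\otimes_{\Z_p}H,\qquad d[h]=[h]\otimes h .
\]
If $(h_i)$ is a basis and $T_i=[h_i]-1$, then $df=\sum_i(1+T_i)\,\partial f/\partial T_i\otimes h_i$. The derivation extends to $\calK$, where its kernel is $\Q_p$.

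\begin{lemma}\label{lem:int}
Suppose that $f\in\calK^\times$ and $df=f\otimes\eta$, with $\eta\in H_\Q$. Then $f\in\Q_p^\times\cdot[H]$.
\end{lemma}

\begin{proof}
Choose $k$ with $h=p^k\eta\in H$. Then $f^{p^k}/[h]$ is constant. Since $\La$ is factorial, after multiplying $f$ by a constant we can assume that $f$ is a unit of $\La$ with augmentation $1$. Then $f^{p^k}=[h]$. In ${\mathbb F}_p[H/p^kH]$ the $p^k$-th power map kills the augmentation ideal, so $[h]$ maps to $1$ there. Hence $h\in p^kH$ and $\eta\in H$. Now $d(f/[\eta])=0$.
\end{proof}

\subsection{Semi-invariant functions}
Let $\Gamma\subset\GL(H)$ be a subgroup. Let $V^0\subset H_\Q$ be the subspace of vectors with finite $\Gamma$-orbit, and set $\bar H=H/(H\cap V^0)$.

\begin{lemma}\label{lem:inv}
Let $f\in\calK^\times$ satisfy $\gamma(f)\in[H]\cdot f$ for all $\gamma\in\Gamma$.

a) If $V^0=0$, then $f\in\Q_p^\times\cdot[H]$.

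b) If $f\in\La$, then its image $\bar f$ in $\Z_p\lps\bar H\rps$ lies in $\Q_p\cdot[\bar H]$.
\end{lemma}

\begin{proof}
Write $\gamma(f)=[h_\gamma]f$ and $\omega=df/f$, so that $\gamma(\omega)=\omega+1\otimes h_\gamma$. Write $f=u/v$ with $u,v\in\La$. At a character $\psi$ with $\psi(uv)\neq0$, the form $\omega$ has a value $\omega(\psi)\in\Qp\otimes H$. If $\gamma$ fixes $\psi$, then
\[
\gamma(\omega(\psi))=\omega(\psi)+h_\gamma .
\]
The stabilizer of a character has finite index in $\Gamma$. So the difference of any two such values is fixed by a subgroup of finite index, and lies in $\Qp\otimes V^0$. Hence all the values have the same image $\eta\in\Qp\otimes\bar H$. The image of
\[
uv\,(v\,du-u\,dv-uv\otimes\eta)
\]
in $\Qp\otimes\La\otimes\bar H$ then vanishes at every character, so it is zero. Comparing coefficients of power series gives $\eta\in\bar H_\Q$. Thus $df$ and $f\otimes\eta$ have the same image in $\calK\otimes\bar H$.

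In case (a) this says $df=f\otimes\eta$. In case (b) it gives $d\bar f=\bar f\otimes\eta$. Both claims now follow from Lemma \ref{lem:int}.
\end{proof}

\section{Rigidity of equivariant homomorphisms}

In this section and the next, $K$ is finitely generated over $\Q$ and $L/K$ is a Galois extension which satisfies \Tor. We set $G=G_K$ and $N=G_L$, so that $N$ is normal in $G$.

\subsection{Rational homomorphisms}
Let $X$ be a smooth projective variety over $K$ and $Y$ a smooth projective curve of genus at least $2$ over $K$. We will freely replace $K$ by a finite extension $K'$ and $L$ by $LK'$. In particular, we can assume that $X$ and $Y$ have rational base points, so that $G$ acts on $\Delta_X$ and $\Delta_Y$. An open subgroup of $\Delta_X$ or $\Delta_Y$ is stable under an open subgroup of $G$. With this action, it is the pro-$p$ fundamental group of a pointed cover defined over a finite extension of $K$.

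For $\alpha:\Delta_X\to\Delta_Y$ and $\sigma\in G$, set ${}^\sigma\alpha=\sigma\alpha\sigma^{-1}$. Write $\alpha\sim\beta$ if $\beta=\inn(\gamma)\alpha$ for some $\gamma\in\Delta_Y$.

\begin{Definition}
We say that $\alpha$ is $L$-rational if ${}^n\alpha\sim\alpha$ for all $n$ in some open subgroup of $N$.
\end{Definition}

This property depends only on the class of $\alpha$. Since $N$ is normal in $G$, it is preserved by $\alpha\mapsto{}^\sigma\alpha$.

\begin{lemma}\label{lem:restrict}
If $\alpha$ is surjective and $L$-rational, and $U\subset\Delta_Y$ is an open subgroup, then the restriction $\alpha^{-1}(U)\to U$ is $L$-rational.
\end{lemma}

\begin{proof}
Write ${}^n\alpha=\inn(\gamma_n)\alpha$. The element $\gamma_n$ is unique because $\Delta_Y$ has trivial center. The map $n\mapsto\gamma_n$ has closed graph, so it is continuous. Hence $\gamma_n\in U$ for $n$ close to $1$.
\end{proof}

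\begin{thm}\label{thm:rigid}
Let $\alpha,\beta:\Delta_X\to\Delta_Y$ be $L$-rational surjections with $\alpha^\ab=\beta^\ab$. Then $\alpha\sim\beta$.
\end{thm}

The proof takes up the rest of this section. We use the notations of \S\ref{ss:modules}, with a subscript $X$ for the objects attached to $\Delta_X$ and no subscript for those attached to $\Delta_Y$.

\subsection{The map on commutator modules}

\begin{prop}\label{prop:key}
Under the assumptions of Theorem \ref{thm:rigid}, the induced maps $\alpha_*,\beta_*:M_X\to M$ satisfy $\beta_*=[h]\alpha_*$ for some $h\in H$.
\end{prop}

\begin{proof}
After enlarging $K$, all of $N$ fixes the classes of $\alpha$ and $\beta$. Set $a=\alpha^\ab=\beta^\ab$, and let $G_0\supset N$ be the stabilizer of $a$ in $G$. View $M$ as a $\La_X$-module through $a$, and set
\[
W=\Hom_{\La_X}(M_X,M)_\Q .
\]
This is a $\La$-module with a semilinear action of $G_0$. Generators of $M_X$ and an embedding of $M$ in a free module give an embedding $\iota:W\hookrightarrow\La_\Q^t$. Let $\calL$ be the set of non-zero $v\in W$ such that $n(v)\in[H]v$ for all $n\in N$. It is stable under $G_0$.

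The map $\inn(\gamma)$ acts on $M$ as multiplication by the image of $\gamma$ in $[H]$. Hence $w=\alpha_*$ and $w'=\beta_*$ belong to $\calL$. They induce the same map
\begin{equation}\label{modI}
(M_X/I_XM_X)_\Q\to(M/IM)_\Q ,
\end{equation}
namely the one given by $\wedge^2a$. This map is surjective, hence non-zero.

\smallskip
1) Suppose that $w_1,\dots,w_r\in\calL$ are linearly independent over $\calK$, and that $v=\sum_if_iw_i\in\calL$ with $f_i\in\calK$. Applying $n\in N$ and comparing coefficients gives $n(f_i)\in[H]f_i$. By \Tor, no non-zero vector of $H_\Q$ has a finite $N$-orbit. So Lemma \ref{lem:inv} (a) gives
\[
f_i\in\Q_p\cdot[H].
\]
In particular, if $w$ and $w'$ are dependent over $\calK$, then $w'=b[h]w$ with $b\in\Q_p$. By (\ref{modI}) we have $b=1$, as desired. From now on we assume that $w$ and $w'$ are independent, and we derive a contradiction.

\smallskip
2) Extend $w_1=w$, $w_2=w'$ to a maximal $\calK$-independent family $w_1,\dots,w_r$ in $\calL$. Some $r\times r$ minor of the matrix $(\iota w_i)_i$ is non-zero. Choose a character $\psi\neq1$ of $H$ at which this minor does not vanish. Then the maps
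\[
w_i(\psi):M_X(\psi a)\to M(\psi)
\]
are linearly independent over $\Qp$.

Choose $z\in G$ which fixes $\psi$ and $\psi a$ and which is a homothety, with scalar $\lambda$, for $X$, $Y$, and the covers given by $\ker(\psi a)$ and $\ker(\psi)$. Then $z\in G_0$. By (\ref{fibre}), $z$ acts as $\lambda$ on both $M_X(\psi a)$ and $M(\psi)$. Therefore
\[
(zw_j)(\psi)=w_j(\psi).
\]
On the other hand $zw_j\in\calL$, so step 1 gives $zw_j=\sum_ib_{ij}[h_{ij}]w_i$ with $b_{ij}\in\Q_p$. Evaluating at $\psi$, we find $b_{ij}=0$ for $i\neq j$. Since $z$ acts as $\lambda^2$ on both sides of (\ref{modI}), we also have $b_{11}=b_{22}=1$. Thus
\begin{equation}\label{zw}
zw=[h]w,\qquad zw'=[h']w',
\end{equation}
for some $h,h'\in H$.

\smallskip
3) Let $\hat\La=\Q_p\lps T_1,\dots,T_{2g}\rps$ and $\hat M$ be the $I$-adic completions of $\La_\Q$ and $M_\Q$. For $\eta=\sum_i\eta_ih_i\in H_\Q$, set $[\eta]=\exp(\sum_i\eta_i\log[h_i])\in\hat\La$. Then $z[\eta]=[\lambda\eta]$. Take $\eta=h/(\lambda-1)$ and $\eta'=h'/(\lambda-1)$. By (\ref{zw}), the $\La_X$-linear map
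\[
v=[-\eta]w-[-\eta']w':M_X\to\hat M
\]
commutes with $z$. By (\ref{modI}) its image lies in $I\hat M$. Suppose that its image lies in $I^k\hat M$, with $k\geq1$. Then $v$ induces a map
\[
(M_X/I_XM_X)_\Q\to I^k\hat M/I^{k+1}\hat M .
\]
The target is a quotient of ${\rm Sym}^k(H_\Q)\otimes\wedge^2H_\Q$, so $z$ acts on it as $\lambda^{k+2}$. On the source, $z$ acts as $\lambda^2$. Hence the induced map is zero. By induction on $k$, we get $v=0$.

It follows that $\iota w'=[\eta'-\eta]\,\iota w$ in $\hat\La^t$. So all $2\times2$ minors of $(\iota w,\iota w')$ vanish, which contradicts the independence of $w$ and $w'$.
\end{proof}

\subsection{Passage to all covers}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Set $U_0=\Delta_Y$ and $U_{i+1}=\ker(U_i\to U_i^\ab/p)$. These are open characteristic subgroups with trivial intersection. Set $U'_i=\alpha^{-1}(U_i)$. We construct $\beta_i\sim\beta$ such that $\beta_i^{-1}(U_i)=U'_i$ and such that $\alpha$ and $\beta_i$ induce the same map $(U'_i)^\ab\to U_i^\ab$. We start with $\beta_0=\beta$.

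Given $\beta_i$, Lemma \ref{lem:restrict} allows us to apply Proposition \ref{prop:key} to the restrictions $U'_i\to U_i$ of $\alpha$ and $\beta_i$. We get $\gamma\in U_i$ such that $\beta_{i+1}=\inn(\gamma)\beta_i$ and $\alpha$ induce the same map
\begin{equation}\label{samecomm}
[U'_i,U'_i]\to[U_i,U_i]^\ab .
\end{equation}
They still agree on $(U'_i)^\ab$, so $\beta_{i+1}^{-1}(U_{i+1})=U'_{i+1}$. Consider the difference
\[
\delta=\alpha-\beta_{i+1}:(U'_{i+1})^\ab\to U_{i+1}^\ab .
\]
It is equivariant for $U'_i$, which acts on the target through $U_i/U_{i+1}$. By (\ref{samecomm}), $\delta$ factors through $U'_{i+1}/[U'_i,U'_i]$, on which $U'_i$ acts trivially. So $\delta$ takes values in the $U_i$-invariants of $U_{i+1}^\ab$. Since $U_{i+1}^\ab$ is torsion-free, the transfer shows that these invariants inject into $U_i^\ab$. But the composition of $\delta$ with $U_{i+1}^\ab\to U_i^\ab$ is zero. Hence $\delta=0$, which completes the induction.

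Now let $x\in\Delta_X$. The surjection $(U'_i)^\ab\to U_i^\ab$ intertwines conjugation by $x$ with conjugation by $\alpha(x)$, and also with conjugation by $\beta_i(x)$. The deck group $\Delta_Y/U_i$ acts faithfully on $U_i^\ab$, so $\alpha(x)\equiv\beta_i(x)$ modulo $U_i$. Thus the closed sets
\[
\{\gamma\in\Delta_Y\ |\ \inn(\gamma)\beta\equiv\alpha\ {\rm mod}\ U_i\}
\]
are non-empty. They decrease with $i$, so they have a common element.
\end{proof}

\section{The centralizer of the Galois group}

We keep the assumptions of the previous section and set $\Delta=\Delta_Y$. Our goal is to show that the centralizer of $N$ in $\Out(\Delta)$ is finite. For an $L$-rational automorphism $\xi$ of $\Delta$, let $r(\xi)$ be the rank of $\xi^k-1$ on $H_\Q$, for $k$ sufficiently divisible. We first bound $r(\xi)$ independently of the curve, and then show that a non-zero $r(\xi)$ would grow in covers.

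\subsection{A congruence for Lefschetz numbers}

\begin{lemma}\label{lem:four}
We have $r(\xi)\leq4$.
\end{lemma}

\begin{proof}
Let $\bar H$ be the quotient of $H$ attached to $\Gamma=\langle\xi\rangle$ in Lemma \ref{lem:inv}. It has rank $r=r(\xi)$. Let $T$ be the kernel of $G\to\GL(H)$.

\smallskip
1) \emph{If $\tau\in T$ and $\psi\neq1$ is a character of $\bar H$, then the eigenvalues of $\tau$ on $\rH_1(\Delta,\psi)$ are roots of unity.}

The automorphisms ${}^\tau\xi$ and $\xi$ are $L$-rational and agree on $H$. By Theorem \ref{thm:rigid}, we have $\xi\tau\xi^{-1}=\inn(\gamma)\tau$ for some $\gamma\in\Delta$. Comparing values at all characters by (\ref{lefschetz}), we get
\[
\xi(R_H(\tau))=R_H(\xi\tau\xi^{-1})\in[H]\cdot R_H(\tau).
\]
The augmentation of $R_H(\tau)$ is $2-2g$. So Lemma \ref{lem:inv} (b) shows that its image in $\Z_p\lps\bar H\rps$ is $(2-2g)[h]$ for some $h\in\bar H$. Therefore
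\[
\tr(\tau\,|\,\rH_1(\Delta,\psi))=(2g-2)\psi(h).
\]
Applying this to all powers of $\tau$, we see that the sequence $\tr(\tau^j)$ takes finitely many values. It satisfies a linear recurrence with non-zero roots, so it is periodic. The claim follows.

\smallskip
2) Fix a homothety $z$ for $Y$, with scalar $\lambda$. Let $n\geq1$, set $Q=\bar H/p^n\bar H$, and let $\psi\neq1$ be a character of $Q$. For some $k\geq 1$ there is a homothety $z'$ with scalar $\lambda^k$, for both $Y$ and the cover given by $\ker(\psi)$, which fixes $\psi$. Then $z^k=\tau z'$ with $\tau\in T$. So $\lambda^{-k}z^k$ acts on $\rH_1(\Delta,\psi)$ as $\tau$, and its eigenvalues are roots of unity by step 1.

The element $z^{p^n}$ acts trivially on $Q$. By what we just saw, the eigenvalues of $\lambda^{-p^n}z^{p^n}$ on $\rH_1(\Delta,\psi)$ are roots of unity. Set
\[
u=z^{cp^{2n}},\qquad \mu=\lambda^{cp^{2n}},
\]
with $c$ as in Lemma \ref{lem:order}. By that lemma, $\mu$ is the only eigenvalue of $u$ on $\rH_1(\Delta,\psi)$.

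\smallskip
3) So $R_Q(u)\in\Z_p[Q]$ takes the value $-(2g-2)\mu$ at every $\psi\neq1$, and the value $1-2g\mu+\mu^2$ at $\psi=1$. This means that
\[
R_Q(u)+(2g-2)\mu=\frac{(1-\mu)^2}{\#Q}\sum_{q\in Q}[q].
\]
Hence $\#Q=p^{rn}$ divides $(1-\mu)^2$. The valuation of $1-\mu$ is $2n$ plus a constant. Letting $n\to\infty$ gives $r\leq4$.
\end{proof}

\subsection{Finiteness}

\begin{lemma}\label{lem:zero}
We have $r(\xi)=0$.
\end{lemma}

\begin{proof}
Suppose $r(\xi)>0$. The restriction of $\xi$ to an open characteristic subgroup $U$ is $L$-rational by Lemma \ref{lem:restrict}. The number $r(\xi|_U)$ is at most $4$ by Lemma \ref{lem:four}, and it does not decrease when $U$ shrinks. After replacing $Y$ by a cover, we can therefore assume that $g\geq3$ and that $r(\xi|_U)=r(\xi)$ for all such $U$. After replacing $\xi$ by a power, we can also assume that $\xi\equiv1$ modulo $2p$ on $H$.

Let $n\geq1$, $Q=H/p^nH$ and $U=\ker(\Delta\to Q)$. Write $\pi_*:U^\ab\to H$ for the natural map, which has image $p^nH$, and $\pi^*:H\to U^\ab$ for the transfer. We have a $\xi$-stable decomposition
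\[
U^\ab_\Q=\pi^*(H_\Q)\oplus\ker(\pi_*)_\Q .
\]
Since $r(\xi|_U)=r(\xi)$, the automorphism $\xi$ has finite order on the second summand. Over $\Qp$, this summand is the sum of the spaces $\rH_1(\Delta,\psi)$ over the characters $\psi\neq1$ of $Q$, and $\xi^{p^n}$ preserves each of them. By Lemma \ref{lem:order}, $u=\xi^{cp^{2n}}$ acts trivially on the second summand. Hence
\[
(u-1)U^\ab\subset(U^\ab)^Q .
\]

Poincar\'e duality identifies $\pi^*$ with the restriction $\rH^1(\Delta,\Z_p)\to\rH^1(U,\Z_p)$. By the inflation-restriction sequence, $(U^\ab)^Q/\pi^*(H)$ embeds in $\rH^2(Q,\Z_p)=\Hom(Q,\Q_p/\Z_p)$, which is killed by $p^n$. Therefore $p^n(u-1)U^\ab\subset\pi^*(H)$. Applying $\pi_*$, and using $\pi_*\pi^*=\#Q=p^{2gn}$, we obtain
\[
(u-1)H\subset p^{(2g-2)n}H .
\]
But $\xi\neq1$ on $H$, so the exact power of $p$ dividing $u-1$ in ${\rm End}(H)$ has exponent $2n$ plus a constant. Since $2g-2>2$, this is a contradiction for large $n$.
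\end{proof}

\begin{thm}\label{thm:finite}
The centralizer $Z$ of the image of $N$ in $\Out(\Delta_Y)$ is finite.
\end{thm}

\begin{proof}
The group $Z$ is compact, and it embeds in $\GL(H)$ by Theorem \ref{thm:rigid}. By Lemma \ref{lem:zero}, its elements have finite order. So $Z$ meets the torsion-free open subgroup $1+2p\,{\rm End}(H)$ trivially.
\end{proof}

\section{The anabelian theorems}

We now combine the above with Mochizuki's theorem. We first treat proper targets of genus at least $2$, and then pass to the general case through covers. Until further notice, $K$ is finitely generated over $\Q$, the extension $L/K$ is Galois and satisfies \Tor, and $k$ is a subfield of $L$. We take $\bar k$ inside $\bar K$. A finite extension of $k$ lies in some $LK'$, so it satisfies the same assumptions.

\subsection{Proper curves}

\begin{prop}\label{prop:proper}
Let $P$ be a smooth projective variety over $k$ and $C$ a smooth projective curve of genus at least $2$ over $k$. Let $\theta:\Delta_P\to\Delta_C$ be a surjection which is compatible with the outer actions of $G_k$. Assume either that \Tate\ holds, or that $P$ is a curve and $\theta$ is an isomorphism. Then $\theta^\ab$ is induced by a unique dominant morphism $P_{\bar k}\to C_{\bar k}$.
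\end{prop}

\begin{proof}
The groups $\Delta_P$ and $\Delta_C$ do not change under base change to $\bar K$. After enlarging $K$, the varieties $P_L$ and $C_L$ have pointed models over $K$, and $N$ fixes the class of $\theta$. We claim that an open subgroup of $G$ fixes this class.

If \Tate\ holds, then $\theta^\ab$ is a $\Q_p$-linear combination of homomorphisms of Albanese varieties, so it is fixed by an open subgroup $G'\subset G$. For $\sigma\in G'$, Theorem \ref{thm:rigid} gives ${}^\sigma\theta\sim\theta$. In the other case, the classes of isomorphisms $\Delta_P\to\Delta_C$ fixed by $N$ form a $G$-stable set. This set is a torsor under the group $Z$ of Theorem \ref{thm:finite}, so it is finite. The claim follows in both cases.

Enlarge $K$ so that $G$ fixes the class of $\theta$. Since $\Delta_C$ has trivial center, the geometrically pro-$p$ fundamental group of $C$ over $K$ is $\Aut(\Delta_C)\times_{\Out(\Delta_C)}G$. The geometrically pro-$p$ fundamental group of $P$ over $K$ normalizes $\ker(\theta)$, so it acts on $\Delta_C$, and this action lifts the outer action of $G$. Hence $\theta$ extends to a surjection between these two groups over $G$. By Theorem \ref{thm:moch}, it is induced by a dominant morphism $f:P_{\bar K}\to C_{\bar K}$. By Lemma \ref{lem:unique}, $f$ is determined by $\theta^\ab$. It is therefore fixed by $\Aut(\bar K/\bar k)$, and so it is defined over $\bar k$.
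\end{proof}

\subsection{Hyperbolic curves}
Let $\Sigma$ be a set of primes containing $p$. We consider two situations together:
\begin{itemize}
\item[a)] $X$ is a smooth variety and $Y$ is a hyperbolic curve over $k$;
\item[b)] $X$ and $Y$ are the generic points of a variety and of a curve over $k$.
\end{itemize}
Let $F$ and $E$ be the function fields of $X$ and $Y$. Let $\tilde F$ and $\tilde E$ be those of the maximal pro-$\Sigma$ \'etale covers of $X_{\bar k}$ and $Y_{\bar k}$. Then $\Pi^\Sigma_X=\Gal(\tilde F/F)$ and $\Pi^\Sigma_Y=\Gal(\tilde E/E)$.

\begin{prop}\label{prop:glue}
Let $\alpha:\Pi^\Sigma_X\to\Pi^\Sigma_Y$ be an open homomorphism over $G_k$. Assume either that \Tate\ holds, or that $X$ is a hyperbolic curve and $\alpha$ is an isomorphism. Then there is a unique $\bar k$-embedding $j:\tilde E\to\tilde F$ such that
\begin{equation}\label{equiv}
\gamma\circ j=j\circ\alpha(\gamma),\qquad\forall\gamma\in\Pi_X^\Sigma .
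\end{equation}
In situation {\rm (a)}, the restriction $j:E\to F$ comes from a dominant morphism $X\to Y$.
\end{prop}

\begin{proof}
After replacing $Y$ by the finite \'etale cover given by the image of $\alpha$, we can assume that $\alpha$ is surjective. Let $U$ run over the intersections of $\Delta_Y^\Sigma$ with open normal subgroups of $\Pi^\Sigma_Y$. Set
\[
E_U=\tilde E^U,\qquad F_U=\tilde F^{\alpha^{-1}(U)} .
\]
These are function fields over $\bar k$. By the Riemann--Hurwitz formula, $E_U$ has genus at least $2$ when $U$ is small, and we consider only such $U$. Let $C_U$ and $P_U$ be smooth projective models of $E_U$ and $F_U$. The groups $\Delta_{C_U}$ and $\Delta_{P_U}$ are quotients of $U$ and $\alpha^{-1}(U)$ which depend only on the function fields.

\smallskip
1) \emph{The map $\alpha$ induces a surjection $\theta_U:\Delta_{P_U}\to\Delta_{C_U}$.}

By purity of the branch locus, it is enough to show that the inertia group of a prime divisor of $P_U$ has trivial image $\bar I$ in $\Delta_{C_U}$. Suppose not, and choose an open normal subgroup $B\subset\Delta_{C_U}$ which does not contain $\bar I$. Since $\bar I$ is procyclic, it has non-zero image in $(\bar IB)^\ab$. The latter is the Tate module of the Jacobian $J$ of a cover of $C_U$. The decomposition group of the divisor has open image in $G_k$ and acts on the inertia group by the cyclotomic character. So $V_pJ$ contains a line on which an open subgroup of $G_k$ acts by $\chi$. By the Weil pairing, $V_pJ$ has a non-zero quotient on which some $G_{LK'}$ acts trivially. By Faltings' theorem and Clifford's theorem, $V_pJ$ is semisimple under the normal subgroup $G_{LK'}$ of $G_{K'}$. So it has non-zero invariants, contrary to \Tor.

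If $X$ is a hyperbolic curve and $\alpha$ is an isomorphism, the same argument applies to $\alpha^{-1}$. In that case $\theta_U$ is an isomorphism.

\smallskip
2) Write $U=\tilde U\cap\Delta_Y^\Sigma$ with $\tilde U$ open and normal in $\Pi_Y^\Sigma$. The fixed fields of $\tilde U$ and $\alpha^{-1}(\tilde U)$ allow us to choose $C_U$ and $P_U$ over a finite extension $k'$ of $k$, and then $\theta_U$ is compatible with the outer actions of $G_{k'}$. By Proposition \ref{prop:proper}, there is a unique $\bar k$-embedding
\[
j_U:E_U\to F_U
\]
which induces $\theta_U^\ab$. For $\gamma\in\Pi_X^\Sigma$, the map $\gamma\circ j_U\circ\alpha(\gamma)^{-1}$ is also a $\bar k$-embedding $E_U\to F_U$. It also induces $\theta_U^\ab$, because $\alpha$ is a homomorphism. So $j_U$ satisfies (\ref{equiv}).

Let $U'\subset U$. Taking invariants under $\alpha^{-1}(U)$ in (\ref{equiv}), we see that $j_{U'}$ maps $E_U$ to $F_U$. This restriction induces a map $\Delta_{P_U}^\ab\to\Delta_{C_U}^\ab$ which agrees with $\theta_U^\ab$ on the image of $\Delta_{P_{U'}}^\ab$. That image has finite index and the target is torsion-free, so the two maps are equal. Hence $j_{U'}$ extends $j_U$, and the union of the $j_U$ is the required $j$. Conversely, an embedding that satisfies (\ref{equiv}) maps $E_U$ to $F_U$ and induces $\theta_U$. So it is unique by Lemma \ref{lem:unique}.

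\smallskip
3) Suppose we are in situation (a). By (\ref{equiv}), $j(E)\subset F$. So $j$ gives a dominant rational map $f$ from $X$ to the smooth compactification $C$ of $Y$. The field $F_U$ belongs to a finite \'etale cover of $X_{\bar k}$. On this cover, $f$ lifts to a rational map to $C_U$, which is a morphism by Lemma \ref{lem:unique}. Hence $f$ is a morphism.

Suppose that a geometric point $y$ of $C\setminus Y$ lies in the image of $f$. Let $e$ be the multiplicity of a component of the divisor $f^{-1}(y)$. This component is unramified in $\tilde F$, so the ramification index of $y$ in each $E_U$ divides $e$. This is impossible, because the inertia groups of the cusps of a hyperbolic curve are infinite in $\Delta_Y^\Sigma$. Hence $f$ maps $X$ to $Y$.
\end{proof}

\begin{thm}\label{thm:main}
Let $K$ be finitely generated over $\Q$, let $L/K$ be a Galois extension, and let $k$ be a subfield of $L$. Let $\Sigma$ be a set of primes containing $p$.

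1) If $L/K$ satisfies \Tor, then {\rm (I)} is bijective for all hyperbolic curves $X$ and $Y$ over $k$.

2) If $L/K$ satisfies \Tor\ and \Tate, then {\rm (H)} is bijective for every smooth variety $X$ and every hyperbolic curve $Y$ over $k$.
\end{thm}

\begin{proof}
A dominant morphism $f:X\to Y$ lifts to a $\bar k$-embedding $j:\tilde E\to\tilde F$, which is unique up to $\Delta_Y^\Sigma$. The homomorphism attached to $f$ is the one defined by (\ref{equiv}). So the existence statement of Proposition \ref{prop:glue} gives the surjectivity in (2), and the uniqueness statement gives the injectivity in (1) and (2). For the surjectivity in (1), apply the proposition to $\alpha$ and to $\alpha^{-1}$. By uniqueness, the two resulting embeddings are inverse to each other, and so are the corresponding morphisms.
\end{proof}

\begin{thm}\label{thm:cyc}
Let $k$ be a subfield of a finitely generated extension of $\Q^\ab$. Then {\rm (H)} is bijective for every smooth variety $X$ over $k$, every hyperbolic curve $Y$ over $k$, and every non-empty set of primes $\Sigma$.
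\end{thm}

\begin{proof}
A finitely generated extension of $\Q^\ab$ has the form $K(\mu_\infty)$, with $K$ finitely generated over $\Q$. Choose $p\in\Sigma$, and apply Proposition \ref{prop:ex} (a) and Theorem \ref{thm:main} (2).
\end{proof}

\subsection{Function fields}
The passage to higher dimension follows the induction of \cite[\S 17]{Mo1}.

\begin{thm}\label{thm:bir}
Let $k$ be a subfield of a finitely generated extension of $\Q^\ab$, and let $E$ and $F$ be function fields of varieties over $k$. Then the natural map
\[
\Hom_k(E,F)\to\Hom^{\rm open}_{G_k}(G_F,G_E)/\Inn(G_{E\bar k})
\]
is bijective.
\end{thm}

\begin{proof}
As before, it is enough to show that for every open $\alpha:G_F\to G_E$ over $G_k$ there is a unique $\bar k$-embedding $j:\bar E\to\bar F$ which satisfies (\ref{equiv}). We use induction on the transcendence degree of $E$, for all fields $k$ as in the statement at once. The case $E=k$ is trivial.

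Otherwise, choose $t\in E\setminus k$ and let $E_1$ be the algebraic closure of $k(t)$ in $E$. The map $G_E\to G_{E_1}$ is surjective. Apply Proposition \ref{prop:glue} in situation (b), with $\Sigma$ the set of all primes, to the composition $G_F\to G_E\to G_{E_1}$. We get a unique equivariant embedding $j_1:\bar E_1\to\bar F$, and any $j$ as above must extend it.

Identify $\bar E_1$ with its image under $j_1$. Then $E_1\subset F$, and $\alpha$ is a homomorphism over $G_{E_1}$. The field $k'=F\cap\bar E_1$ is finite over $E_1$, and $\alpha$ is an open homomorphism $G_F\to G_{Ek'}$ over $G_{k'}$. Both $F$ and $Ek'$ are function fields of varieties over $k'$, and $k'$ is again a subfield of a finitely generated extension of $\Q^\ab$. By induction, there is a unique $\bar E_1$-embedding $\bar E\to\bar F$ which satisfies (\ref{equiv}).
\end{proof}

\end{document}
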